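\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\rk}{\mathrm k}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RO}{\mathrm O}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}

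\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Deligne's periods and Shalika periods]
{On Deligne's periods and the Shalika periods for the standard $L$-functions of symplectic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne's conjecture expresses critical $L$-values through the periods of a motive. For the standard $L$-functions of symplectic type on $\GL_{2n}$, Jiang, Liu, Sun and Tian express these values through Shalika periods, which are defined without reference to a motive. We compare the two kinds of periods in every rank, for the Steinberg part of the middle cohomology of a compact orthogonal Shimura variety. Up to an algebraic factor, the motivic quotient $c^+/c^-$ is the quotient of twisted central values predicted by Deligne, whenever these values are nonzero. The result treats all forms of a given weight and type together. The proof compares the analytic torsion of the Shimura variety with that of a hyperbolic $2n$-manifold, and computes the regulators of the latter by theta lifting.
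\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deligne's conjecture (\cite{D79}) says that a critical value of the $L$-function of a motive is an algebraic multiple of a determinant of periods of that motive. For regular algebraic cuspidal representations $\Pi$ of $\GL_{2n}$ of symplectic type, D.~Jiang, D.~Liu, B.~Sun and F.~Tian (\cite{JLST}) prove an automorphic form of this statement. In it the determinant is replaced by a Shalika period $\Omega_\varepsilon(\Pi)$, which depends on a sign $\varepsilon$ and is defined on a locally symmetric space of $\GL_{2n}$. For $n\geq 2$ this space is not an algebraic variety, and the relation between $\Omega_\varepsilon(\Pi)$ and Deligne's periods is left open. In this paper, we show that the two depend on the sign in the same way, in an averaged sense that we now make precise.

Let $\Qb$ be the algebraic closure of $\BQ$ in $\BC$. For $a,b\in\BC^\times$, write $a\sim b$ if $a/b\in\Qb$. Let $\rk\neq\BQ$ be a totally real field with adele ring $\BA=\BA_f\times\rk_\infty$. Fix an integer $n\geq 2$ and a finite place $u$ of $\rk$. A \emph{sign} is a character $\varepsilon=\otimes_{w\mid\infty}\varepsilon_w$ of $\pi_0(\rk_\infty^\times)$. Write $\sgn_v$ for the sign that is nontrivial exactly at $v$, and put $\sgn:=\prod_{v\mid\infty}\sgn_v$. A quadratic character is allowed to be trivial.

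For each real place $w$, fix a highest weight
\[
\lambda_w=(\lambda_{w,1}\geq\dots\geq\lambda_{w,n}\geq 0)\in\BZ^n
\]
of $\SO_{2n+1}$. Let $E_w$ be the corresponding irreducible representation over $\Qb$, and put $E:=\otimes_{w\mid\infty} E_w$. We assume throughout that
\begin{equation}\label{reg}
\lambda_{w,1}>\dots>\lambda_{w,n}>0\quad\textrm{for at least two real places $w$.}
\end{equation}
Let $\pi_\lambda=\otimes_{w\mid\infty}\pi_{\lambda_w}$ be the generic cohomological representation of $\GL_{2n}(\rk_\infty)$ whose coefficient system has highest weight $(\lambda_{w,1},\dots,\lambda_{w,n},-\lambda_{w,n},\dots,-\lambda_{w,1})$ at $w$.

In this paper, a cuspidal representation $\Pi$ of $\GL_{2n}(\BA)$ is called \emph{symplectic} if $\oL(s,\Pi,\wedge^2)$ has a pole at $s=1$. If $\Pi$ is symplectic and $\Pi_\infty\cong\pi_\lambda$, then \cite[Theorem 1.6]{JLST} gives
\begin{equation}\label{JLST}
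\oL(\half+j,\Pi\otimes\chi)\in\Qb\cdot\Omega_{\chi_\infty\sgn^j}(\Pi)
\end{equation}
for all Hecke characters $\chi$ of finite order and all integers $j$ with $|j|\leq\min_w\lambda_{w,n}$. Here $\oL$ is the complete $L$-function, and the points $\half+j$ are exactly the critical ones.

We now introduce the motive. For each real place $v$, let $V^{(v)}$ be a quadratic space over $\rk$ that has signature $(2n-1,2)$ at $v$ and is positive definite at the other real places. We choose these spaces with a common finite part, and write $G_f=G_u\times G_f^u$ for its special orthogonal group. The Shimura variety $\mathrm{Sh}^{(v)}$ of $\mathrm{Res}_{\rk/\BQ}\SO(V^{(v)})$ is projective of dimension $2n-1$. Fix an open compact subgroup $K^u\subset G_f^u$ such that $JK^u$ is neat for every open compact subgroup $J\subset G_u$. This holds as soon as $K^u$ is small enough at one place. Fix also an irreducible smooth representation $\tau$ of $K^u$ over $\Qb$. Writing $\St$ for the Steinberg representation, put
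\begin{equation}\label{Mv}
M_v:=\Hom_{G_u\times K^u}\left(\St\otimes\tau,\ \oH^{2n-1}(\mathrm{Sh}^{(v)}(\BC),E)\right).
\end{equation}
These $\Qb$-vector spaces are the Betti realizations, at the real places, of one motive $M$ over $\rk$, in the sense of systems of realizations (see \cite{Mi90}).

For a symplectic $\Pi$, put
\begin{equation}\label{mPi}
m(\Pi):=\sum_{\sigma^u}\dim\Hom_{K^u}(\tau,\sigma^u),
\end{equation}
where $\sigma^u$ runs over the packet of representations of $G_f^u$ attached to $\Pi$. Let $\CF$ be the set of symplectic $\Pi$ such that
\[
\Pi_\infty\cong\pi_\lambda,\qquad \Pi_u\cong\St,\qquad m(\Pi)>0 .
\]
It is finite. We shall see that $\dim M_v=2d$, where $d:=n\sum_{\Pi\in\CF}m(\Pi)$. Put
\[
\oL(s,\CF\otimes\chi):=\prod_{\Pi\in\CF}\oL(s,\Pi\otimes\chi)^{m(\Pi)},
\]
and let $\oL_f(s,\CF\otimes\chi)$ be its finite part. By the recipe of Langlands and Kottwitz, $\oL_f(s-n+\half,\CF)$ is the $L$-function to be attached to $M$. This identification motivates our statements, but is not used in them or in their proofs.

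The space $M_v$ carries a Hodge structure of weight $2n-1$ and an infinite Frobenius, whose eigenspaces we denote by $M_v^\pm$. Deligne's periods are
\begin{equation}\label{cpm}
c^\pm(M_v):=\det\left(M_v^\pm\otimes\BC\xrightarrow{\ \sim\ }(M_v\otimes\BC)/F^n\right)\in\BC^\times/\Qb^\times,
\end{equation}
computed in algebraic Betti and de Rham bases. The quotient $c^+(M_v)/c^-(M_v)$ does not depend on the basis of the target.

\begin{dfn}\label{def:vis}
A sign $\varepsilon$ is \emph{visible} for $\Pi\in\CF$ if $\oL(\half,\Pi\otimes\chi)\neq0$ for some quadratic Hecke character $\chi$ with $\chi_\infty=\varepsilon$.
\end{dfn}

Our main result is as follows.

\begin{thm}[Motivic period relation]\label{main}
Let $v$ be a real place and $\varepsilon$ a sign. Put $\varepsilon':=\varepsilon\cdot\sgn_v$ and $\delta:=(-1)^n\varepsilon_v(-1)$.
\begin{enumerate}
\item For all quadratic Hecke characters $\chi$ and $\chi'$ with $\chi_\infty=\varepsilon$ and $\chi'_\infty=\varepsilon'$, the numbers
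\[
\frac{\oL(\half,\CF\otimes\chi)}{c^{\delta}(M_v)}\qquad\textrm{and}\qquad\frac{\oL(\half,\CF\otimes\chi')}{c^{-\delta}(M_v)}
\]
are linearly dependent over $\Qb$.
\item If $\varepsilon$ and $\varepsilon'$ are visible for every $\Pi\in\CF$, then
\[
\frac{c^{\delta}(M_v)}{c^{-\delta}(M_v)}\ \sim\ \prod_{\Pi\in\CF}\left(\frac{\Omega_\varepsilon(\Pi)}{\Omega_{\varepsilon'}(\Pi)}\right)^{m(\Pi)}.
\]
\end{enumerate}
\end{thm}

Together with \eqref{JLST}, this has the following consequence.

\begin{cor}\label{cor}
Assume that every sign is visible for every $\Pi\in\CF$. Then there is a single constant $\gamma\in\BC^\times$ such that
\[
\oL_f(\half+j,\CF\otimes\chi)\ \in\ \Qb\cdot\gamma\cdot\prod_{v\mid\infty}(2\pi\mathrm i)^{(n+j)d}\,c^{(-1)^{n+j}\chi_v(-1)}(M_v)
\]
for all critical points $\half+j$ and all Hecke characters $\chi$ of finite order.
\end{cor}

The product on the right is Deligne's period of $\mathrm{Res}_{\rk/\BQ}(M(n+j)\otimes\chi)$, up to an algebraic factor. So under the assumption of the corollary, Deligne's conjecture modulo $\Qb^\times$ for one nonzero critical value of one twist of $M$ implies it for all critical values of all twists.

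We make some remarks on the scope of these results.

\begin{rmk}
Theorem \ref{main} falls short of Deligne's conjecture in three respects. It concerns the whole family $\CF$ and not its individual members. It holds modulo $\Qb^\times$. Finally, it does not determine $\gamma$, which should be algebraic.

Part (1) has no non-vanishing hypothesis, but it has content only when both central values are nonzero. Visibility is the analogue for quadratic characters of \cite[Condition 8.5]{JLST}, and we do not prove it. It is expected to hold always (see \cite{BFH96}, and \cite{FH95} for $\GL_2$). Root numbers give no obstruction, because the unramified quadratic twist changes the root number of $\Pi_u\cong\St$.

We use the endoscopic classification for odd orthogonal groups as published in \cite{A13,I24,Sh24}, and we inherit its dependence on the twisted weighted fundamental lemma.
\end{rmk}

The next two remarks concern earlier work.

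\begin{rmk}
For $n=1$ the motives come from Shimura curves, and the corresponding period relations go back to G.~Shimura (\cite{Shi81}) and H.~Yoshida (\cite{Yo95}). For general $n$, the results of H.~Grobner and A.~Raghuram (\cite{GR14}) and of \cite{JLST} involve only automorphic periods. The same is true of the theorem of G.~Harder and A.~Raghuram (\cite{HR20}) on ratios of successive critical values, whose relative period is expected to be a quotient $c^+/c^-$. S.-Y.~Chen (\cite{Ch22}) reaches motivic periods for symmetric powers of modular forms, where they are monomials in the periods of a motive of rank two. We know of no earlier theorem that relates $c^+/c^-$ to $L$-values for general symplectic motives of arbitrary rank.
\end{rmk}

\begin{rmk}
The work on Deligne's conjecture over CM fields begun by M.~Harris (see \cite{H97,GHL,Fac26}) proceeds through Petersson norms of rational de Rham classes. Such norms are adapted to the product $c^+c^-$, but they do not determine the quotient. Indeed, multiply the rational structure of $M_v^+$ by a real number $t$, and that of $M_v^-$ by $t^{-1}$. This preserves the polarization and all Petersson norms, and it multiplies $c^+/c^-$ by $t^{2d}$. So one needs information on the Betti structure itself.
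\end{rmk}

We obtain this information from the Cheeger--M\"uller theorem. The quotient $c^+/c^-$ is a regulator, namely the Gram determinant of a rational basis of $M_v^+$ for the $L^2$-metric (Proposition \ref{prop:period}). Two key results then give Theorem \ref{main}.

The first is a \emph{comparison of regulators} (Theorem \ref{thm:comp}). We replace $\SO(2n-1,2)$ by its inner form $\SO(2n,1)$, and thus the Shimura variety by a compact hyperbolic manifold of dimension $2n$. Both manifolds have an involution that reverses the orientation. An archimedean character identity (Theorem \ref{thm:arch}) shows that the Steinberg parts of their equivariant analytic torsions agree up to the sign $(-1)^{n-1}$. Hence a determinant of size $n$ for each form on the Shimura variety is traded for the norm of one class on the hyperbolic manifold. This step needs no non-vanishing hypothesis. The idea of comparing regulators of inner forms through analytic torsion is due to F.~Calegari and A.~Venkatesh (\cite{CV19}) in the case of hyperbolic three-manifolds. Equivariant versions were studied by M.~Lipnowski (\cite{Lip16}), and our archimedean computation is modeled on that of H.~Moscovici and R.~Stanton (\cite{MSt91}).

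The second is a \emph{formula for the hyperbolic regulator} of an individual form (Theorem \ref{thm:hyp}). The lift of Kudla--Millson and Funke--Millson (\cite{KM90,FM06}) takes a rational class to a Siegel modular form of half-integral weight with algebraic Fourier coefficients. The same representation is also lifted from a definite quadratic space. Comparing the two Rallis inner product formulas expresses the regulator as a quotient of central values. For $n=1$ this use of forms of half-integral weight is Shimura's (\cite{Shi81}). A symmetry argument makes it unnecessary to evaluate any archimedean zeta integral.

The paper is organized as follows. Section \ref{sec:spec} recalls the automorphic spectrum of the groups involved. Section \ref{sec:reg} defines the regulators and relates them to Deligne's periods. We prove the archimedean identity in Section \ref{sec:arch} and compare the regulators in Section \ref{sec:tors}. The hyperbolic regulators are computed in Section \ref{sec:theta}. In Section \ref{sec:end} we prove Theorem \ref{main} and Corollary \ref{cor}.

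\section{Inner Forms and Their Automorphic Spectra}\label{sec:spec}

Fix a real place $v$ until the end of Section \ref{sec:theta}. A quadratic space $U$ over $\rk$ is said to have \emph{type} $q\in\{0,1,2\}$ if it has signature $(2n+1-q,q)$ at $v$ and is positive definite at the other real places. Such a space is anisotropic. We write $H:=\SO(U)$ and $H_w:=H(\rk_w)$.

The space $V:=V^{(v)}$ has type $2$. Choose $a\in\rk^\times$ that is negative exactly at $v$. There is a space $V'$ of type $1$, with the same determinant as $aV$, such that $V'_w\cong aV_w$ for all $w\neq u,v$. Indeed, the Hasse invariant at $u$ can be chosen so that the product formula holds. Put
\[
G:=\SO(V),\qquad G':=\SO(V').
\]
Then $G_v=\SO(2n-1,2)$ and $G'_v=\SO(2n,1)$, and we identify $G_w=G'_w$ for $w\neq u,v$.

A generic parameter for $H$ is an isobaric sum $\Pi$ of distinct symplectic cuspidal representations, of total rank $2n$. Write $\CP_H(\Pi_w)$ for the associated local packet of $H_w$. At a real place it is the packet of Langlands, and it may be empty. We call an irreducible automorphic representation $\sigma$ of $H(\BA)$ \emph{relevant} if $\sigma_w\cong E_w\otimes\BC$ for all real $w\neq v$.

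\begin{prp}\label{prop:spec}
Let $\sigma$ be relevant.
\begin{enumerate}
\item The parameter $\Pi$ of $\sigma$ is generic, and $\sigma_w\in\CP_H(\Pi_w)$ for all $w$.
\item The representation $\sigma_u$ is not trivial. It is the Steinberg representation if and only if $\Pi_u$ is. In that case $\Pi$ is cuspidal and $\CP_H(\Pi_u)=\{\St\}$.
\item If $\sigma_v$ has the infinitesimal character of $E_v$, then $\Pi_\infty\cong\pi_\lambda$ and $\sigma_v$ is a discrete series representation. If moreover $\Pi$ is cuspidal, then every $\sigma_w$ is tempered.
\end{enumerate}
Conversely, if $\Pi$ is cuspidal and symplectic, then every representation $\otimes'_w\sigma_w$ with $\sigma_w\in\CP_H(\Pi_w)$, unramified for almost all $w$, occurs exactly once in $L^2(H(\rk)\backslash H(\BA))$.
\end{prp}

\begin{proof}
By \cite{Sh24}, $\sigma$ has an Arthur parameter with the same infinitesimal character. By \eqref{reg} there is a real place $w\neq v$ at which no two of the entries $\pm(\lambda_{w,i}+n-i+\half)$ of this character differ by $1$. So the parameter is trivial on Arthur's $\mathrm{SL}_2$. Now (1) and the converse statement follow from the multiplicity formula for generic parameters (\cite{I24}, extending \cite{A13}), which imposes no condition when $\Pi$ is cuspidal.

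The exponents of $\Pi_w$ lie in $(-\half,\half)$. This excludes the trivial representation at $u$. The Steinberg representation forms the packet of the Steinberg parameter, which is irreducible. This proves (2). In (3) the exponents of $\Pi_v$ lie in $\half\BZ$, so they vanish. Since the infinitesimal character is regular, the parameter of $\Pi_v$ is discrete. If $\Pi$ is cuspidal, it is tempered at the finite places by \cite{Ca12}, applied after a quadratic CM base change.
\end{proof}

\section{Cohomology Groups and Regulators}\label{sec:reg}

\subsection{Cohomology groups}\label{ssec:coh}
Let $U$ have type $q$. Let $K_v$ be a maximal compact subgroup of $H_v$, with identity component $K_v^0$ and Cartan decomposition $\h_v=\mathfrak k_v\oplus\p$. For a neat open compact subgroup $K\subset H(\BA_f)$, put
\[
X_H(K):=H(\rk)\backslash\left(H_v/K_v^0\times H(\BA_f)/K\right).
\]
This is a closed oriented manifold of dimension $2d_H$, where $d_H=0$, $n$, $2n-1$ for $q=0,1,2$ respectively. We give it the metric defined by the form $\half\tr(XY)$ on $\h_v$. Put
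\[
\oH^p_H:=\varinjlim_K\oH^p(X_H(K),E).
\]
This is an admissible representation of $H(\BA_f)$ over $\Qb$. By Matsushima's formula,
\begin{equation}\label{mats}
\oH^p_H\otimes\BC=\bigoplus_\sigma\oH^p(\h_v,K_v^0;\sigma_v\otimes E_v)\otimes\sigma_f,
\end{equation}
where $\sigma$ runs over the relevant representations, counted with multiplicity. By Proposition \ref{prop:spec}, only discrete series $\sigma_v$ contribute. Hence $\oH^p_H=0$ for $p\neq d_H$ (\cite[II.5]{BW00}), and
\[
\oH_H^{d_H}=\bigoplus_{\sigma_f}\oH(\sigma_f)\otimes\sigma_f,\qquad \oH(\sigma_f):=\Hom_{H(\BA_f)}(\sigma_f,\oH_H^{d_H}).
\]
Here we use the same symbol for $\sigma_f$ and for its model over $\Qb$.

Suppose that $q>0$. Then $H_v$ has two connected components. Let $\sn$ be the nontrivial character of $\pi_0(H_v)=K_v/K_v^0$, and let $\iota$ be the nontrivial element of this group. Right translation by $\iota$ is an isometric involution of $X_H(K)$. It has no fixed point, since $K$ is neat. It reverses the orientation, since $K_v$ acts on $\det\p$ by $\sn$. A superscript $\pm$ denotes an eigenspace of $\iota$.

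Each discrete series representation of $H_v$ is induced from the identity component. So if it has the infinitesimal character of $E_v$, its cohomology in \eqref{mats} is the sum of two lines, one of each sign. A discrete series packet has one element if $q=1$, and $n$ elements if $q=2$. Thus for $\sigma_f$ occurring in $\oH^{d_H}_H$ with cuspidal parameter,
\begin{equation}\label{dims}
\dim\oH(\sigma_f)^\pm=\begin{cases}1,&\textrm{if }q=1,\\ n,&\textrm{if }q=2.\end{cases}
\end{equation}

\subsection{Regulators}
We shall use the following standard fact several times.

\begin{lem}\label{lem:herm}
Let $A$ be an admissible representation over $\Qb$ of a locally profinite group, such that $A\otimes\BC$ is irreducible and unitary. Then a positive multiple of the invariant inner product takes algebraic values on $A$.
\end{lem}

\begin{proof}
The complex conjugate of $A$ and the contragredient of $A$ are isomorphic over $\BC$, hence over $\Qb$. So $A$ has a nonzero invariant sesquilinear form with algebraic values. It is proportional to the inner product by Schur's lemma. Divide it by its value at $(x,x)$ for some nonzero $x\in A$.
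\end{proof}

Let $\vartheta$ be the central element of $K_v$ that induces the Cartan involution. Choose a Hermitian form $h$ on $E$ with algebraic values, invariant under $H(\rk_\infty)$, such that $h(x,\vartheta y)$ is positive definite. The latter form defines the usual admissible metric on the flat bundle $E\otimes\BC$. Fix a Haar measure on $H(\BA_f)$ for which open compact subgroups have rational volume. On $\oH_H^{d_H}\otimes\BC$ we then have the sesquilinear cup product and the $L^2$-product of harmonic forms:
\[
b(x,y):=\int h(x\wedge y),\qquad \la x,y\ra=b(x,Cy),\qquad\textrm{where } C:=*\otimes\vartheta .
\]
The form $b$ takes algebraic values on $\oH_H^{d_H}$. The operator $C$ preserves harmonic forms, commutes with $H(\BA_f)$, and satisfies $C^2=\pm1$. We normalize the inner product of each $\sigma_f$ by Lemma \ref{lem:herm}, and transfer $b$, $\la\,,\,\ra$ and $C$ to $\oH(\sigma_f)\otimes\BC$.

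\begin{dfn}
Suppose that $q>0$. The \emph{regulator} $R^\pm(\sigma_f)$ is the Gram determinant $\det(\la x_i,x_j\ra)$ of a $\Qb$-basis $\{x_i\}$ of $\oH(\sigma_f)^\pm$. It is well defined up to $\sim$. For $H\in\{G,G'\}$, put
\begin{equation}\label{RH}
R_H^\pm:=\prod_{\sigma_f=\St\otimes\sigma^u}R^\pm(\sigma_f)^{\dim\Hom_{K^u}(\tau,\sigma^u)},
\end{equation}
where $\sigma_f$ runs over the constituents of $\oH_H^{d_H}$ that are Steinberg at $u$.
\end{dfn}

By Proposition \ref{prop:spec}, the $\sigma_f$ that contribute to \eqref{RH} have their parameters in $\CF$, and the exponents of those with parameter $\Pi$ add up to $m(\Pi)$.

\begin{lem}\label{lem:dual}
Suppose that $q>0$. Then, in algebraic bases,
\[
R^\pm(\sigma_f)\sim\det\left(C:\oH(\sigma_f)^\pm\otimes\BC\to\oH(\sigma_f)^\mp\otimes\BC\right).
\]
In particular, $R^+(\sigma_f)\cdot R^-(\sigma_f)\sim1$.
\end{lem}

\begin{proof}
Since $\iota$ reverses the orientation, we have $b(\iota x,\iota y)=-b(x,y)$ and $C\iota=-\iota C$. So $b$ is a perfect pairing between $\oH(\sigma_f)^+$ and $\oH(\sigma_f)^-$, with algebraic values. The identity $\la x,y\ra=b(x,Cy)$ shows that $R^\pm(\sigma_f)\sim\overline{\det C}$. The first assertion follows because $R^\pm(\sigma_f)$ is real. The second follows from $C^2=\pm1$.
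\end{proof}

\subsection{Deligne's periods as regulators}
For $H=G$, the space $G_v/K_v^0$ is the space of oriented negative planes in $V_v$, and $X_G(K)$ is the set of complex points of $\mathrm{Sh}^{(v)}$ at level $K$. The involution $\iota$ reverses the orientation of the plane. It is the complex conjugation of the canonical model (\cite{MS81}), so it induces the infinite Frobenius. We have
\begin{equation}\label{Mdec}
M_v=\bigoplus_{\sigma_f=\St\otimes\sigma^u}\oH(\sigma_f)\otimes\Hom_{K^u}(\tau,\sigma^u),
\end{equation}
which has dimension $2d$ by \eqref{dims}.

\begin{prp}\label{prop:period}
We have $c^\pm(M_v)/c^\mp(M_v)\sim R_G^\pm$.
\end{prp}

\begin{proof}
By \eqref{Mdec} it suffices to treat each $N:=\oH(\sigma_f)\otimes\BC$ separately. Harmonic forms decompose orthogonally according to their type $(r,s)$ as differential forms and the Hodge type $(a,-a)$ of their values in $E_v$. Such a summand has Hodge type $(r+a,s-a)$ (\cite{Z81}). In the middle degree $C$ preserves each summand, while $\iota$ exchanges the summands indexed by $(r,s,a)$ and $(s,r,-a)$. Since $r+s=2n-1$, we obtain a $C$-stable decomposition $N=F^n\oplus\iota F^n$.

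Let $I$ act by $-1$ on $F^n$ and by $+1$ on $\iota F^n$. Then $I$ anticommutes with $\iota$, and $Ix\equiv x$ modulo $F^n$. Therefore the projection $N^\pm\to N/F^n$ is the composition of $I:N^\pm\to N^\mp$ with the projection $N^\mp\to N/F^n$. This gives
\[
c^\pm/c^\mp=\det(I:N^\pm\to N^\mp).
\]
The operator $IC$ preserves $N^\pm$, and its square is $\pm1$. So its determinant on $N^\pm$ is a root of unity. Now apply Lemma \ref{lem:dual}.
\end{proof}

\section{An Archimedean Character Identity}\label{sec:arch}

In this section $H\in\{G,G'\}$. For a representation $Z$ of a compact group, put $\Lambda_t(Z):=\sum_p(-t)^p\wedge^pZ$. For an admissible representation $\pi$ of $H_v$ of finite length, define
\[
e(\pi):=\sum_p(-1)^p\,p\cdot\tr\left(\iota\mid(\pi\otimes\wedge^p\p^*\otimes E_v)^{K_v^0}\right).
\]
Equivalently,
\begin{equation}\label{epi}
e(\pi)=\dim(\pi\otimes B)^{K_v}-\dim(\pi\otimes\sn\otimes B)^{K_v},\qquad B:=\frac{d}{dt}\Big|_{t=1}\Lambda_t(\p^*)\otimes E_v .
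\end{equation}
For the component $\Pi_v$ of a generic parameter, put $e_H(\Pi_v):=\sum_{\pi\in\CP_H(\Pi_v)}e(\pi)$.

\begin{thm}\label{thm:arch}
We have $e_G(\Pi_v)=(-1)^{n-1}e_{G'}(\Pi_v)$.
\end{thm}

\begin{proof}
The parameter of $\Pi_v$ is a discrete parameter of a Levi subgroup
\[
\GL_1^a\times\GL_2^b\times\SO_{2m+1},\qquad a+2b+m=n,
\]
of the split form. If this Levi subgroup does not transfer to $H_v$, the packet is empty. Otherwise let $P=LN$ be a corresponding parabolic subgroup of $H_v$. In the Grothendieck group, the sum of the members of the packet is
\[
\pi=\Ind_P^{H_v}\rho,
\]
where $\rho$ is the sum of the members of the discrete packet of $L$. By Frobenius reciprocity, we may replace $(\pi,K_v)$ in \eqref{epi} by $(\rho,K_L)$, where $K_L:=K_v\cap L$. As a representation of $K_L$,
\[
\p\cong\mathfrak a\oplus\p_0\oplus\mathfrak n .
\]
Here $\mathfrak a$ is trivial of dimension $a+b$, the space $\p_0$ is the noncompact part of the derived algebra of $L$, and $\mathfrak n$ is the Lie algebra of $N$. We distinguish three cases.

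{\bf Case 1.} $a+b\geq2$. Then $\Lambda_t(\p^*)|_{K_L}$ is divisible by $(1-t)^2$. So $B|_{K_L}=0$, and $e_H(\Pi_v)=0$ for both groups.

{\bf Case 2.} $a=0$. Twisting by $\sn|_L$ fixes the discrete series of each factor $\GL_2(\BR)$, and preserves the discrete packet of the orthogonal factor. So $\rho\otimes\sn\cong\rho$. By \eqref{epi}, $e_H(\Pi_v)=0$ for both groups.

{\bf Case 3.} $a=1$ and $b=0$. Then $L=\BR^\times\times H_0$ and $\rho=\xi\otimes\rho_0$, where $\xi$ is a character and
\[
H_0=\SO(2n-2,1)\ \textrm{ for }G,\qquad H_0=\SO(2n-1)\ \textrm{ for }G'.
\]
For $G'$, the representation $\rho_0$ is an irreducible algebraic representation $A_0$ of $\SO_{2n-1}(\BC)$. For $G$, it is the unique discrete series representation with the infinitesimal character of $A_0$. Let $K_0:=K_v\cap H_0$. For a virtual algebraic representation $A$ of $\SO_{2n-1}(\BC)$, put
\[
\mathrm{EP}_H(A):=\dim(\rho_0\otimes\Lambda_1(\p_0^*)\otimes A)^{K_0}.
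\]
This is the Euler characteristic of $\oH^*(\h_0,K_0;\rho_0\otimes A)$. Since $A_0$ is self-dual, $\mathrm{EP}_{G'}(A)$ is the multiplicity of $A_0$ in $A$. For $G$, the representation $\rho_0$ is induced from a discrete series representation of the identity component of $H_0$. By \cite[II.5]{BW00}, its cohomology with irreducible coefficients $A$ vanishes unless $A\cong A_0$, and then it is a line in degree $n-1$. Hence
\begin{equation}\label{EP}
\mathrm{EP}_G(A)=(-1)^{n-1}\mathrm{EP}_{G'}(A).
\end{equation}

Write $\Lambda_1(\mathfrak n_\BC^*)\otimes E_v=A^++A^-$, where $-1\in\BR^\times$ acts on $A^\pm$ by $\pm1$. These virtual representations of $\SO_{2n-1}(\BC)$ depend only on the complexification of $(H_v,P)$, so they are the same for $G$ and $G'$. We have
\[
B|_{K_L}=-\Lambda_1(\p_0^*)\otimes(A^++A^-).
\]
The element $-1\in\BR^\times$ acts by $-1$ on a hyperbolic plane and trivially on its orthogonal complement. So $\sn(-1)=-1$. Also $\rho_0\otimes\sn\cong\rho_0$. With $s:=\xi(-1)$, formula \eqref{epi} becomes
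\[
e_H(\Pi_v)=-\mathrm{EP}_H(A^{s})+\mathrm{EP}_H(A^{-s}).
\]
The theorem now follows from \eqref{EP}.
\end{proof}

\section{Analytic Torsion and the Comparison of Regulators}\label{sec:tors}

The main result of this section is the following.

\begin{thm}[Comparison of Regulators]\label{thm:comp}
We have $R_G^+\sim R_{G'}^+$ and $R_G^-\sim R_{G'}^-$.
\end{thm}

\subsection{The Cheeger--M\"uller theorem}
Let $Y$ be a closed Riemannian manifold, of any dimension and not necessarily orientable. Let $\CE$ be a local system of finite-dimensional $\Qb$-vector spaces on $Y$, with a Hermitian metric on $\CE\otimes\BC$. Assume that local generators of $\det\CE$ have constant algebraic length. Let $\zeta_p(s)$ be the zeta function of the nonzero spectrum of the Laplacian $\Delta_p$ on $\CE$-valued $p$-forms. Let $R_p(\CE)$ be the Gram determinant of a $\Qb$-basis of $\oH^p(Y,\CE)$ for the $L^2$-product.

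\begin{lem}\label{lem:CM}
We have
\[
\prod_pR_p(\CE)^{(-1)^p}\sim\exp\Big(\sum_p(-1)^p\,p\,\zeta_p'(0)\Big).
\]
\end{lem}

\begin{proof}
The left side divided by the right side is the square of the Ray--Singer norm of an algebraic generator of $\det\oH^*(Y,\CE)$. Since the metric on $\det\CE$ is flat, the Ray--Singer metric equals the Milnor metric of a Morse--Smale complex. This is the Cheeger--M\"uller theorem in the form given by Bismut and Zhang (\cite[Theorem 0.2]{BZ92}; see also \cite{Mu93}). The Morse--Smale complex is defined over $\Qb$, and an algebraic generator of its determinant line has algebraic length. So the Milnor norm is algebraic.
\end{proof}

\subsection{Isolating the Steinberg part}
Let $H\in\{G,G'\}$, and let $r\geq 1$ be the split rank of $H_u$. Let $x$ run over representatives of the $H_u$-orbits of facets in the building of $H_u$. Write $J_x$ for the stabilizer of $x$, which is open and compact, and $o_x$ for its orientation character. For a nontrivial irreducible unitary representation $\pi$ of $H_u$, Casselman's theorem (see \cite[\S2]{K88}) gives
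\begin{equation}\label{EPu}
\sum_x(-1)^{r+\dim x}\dim\Hom_{J_x}(o_x,\pi)=\begin{cases}1,&\textrm{if }\pi\cong\St,\\0,&\textrm{otherwise.}\end{cases}
\end{equation}

Put $K_x:=J_xK^u$ and $Y_x:=X_H(K_x)/\iota$. Let $\CE_x^+$ be the local system on the closed manifold $Y_x$ attached to $E\otimes(o_x\otimes\tau)^\vee$. Let $\CE_x^-$ be its twist by the sign character of the double cover $X_H(K_x)\to Y_x$. Give $\tau$ an invariant inner product with algebraic values. The metric on $\det E$ is the absolute value of the determinant of the flat form $h$. So Lemma \ref{lem:CM} applies to $\CE_x^\pm$.

The cohomology of $\CE_x^\pm$ is concentrated in degree $d_H$, where it is
\[
\bigoplus_{\sigma_f}\oH(\sigma_f)^\pm\otimes\Hom_{K_x}(o_x\otimes\tau,\sigma_f).
\]
This decomposition is orthogonal and defined over $\Qb$, and the inner product on each second factor has algebraic values. By \eqref{EPu} and Proposition \ref{prop:spec} (2),
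\begin{equation}\label{regx}
\prod_xR_{d_H}(\CE_x^\pm)^{(-1)^{r+\dim x}}\sim R_H^\pm .
\end{equation}

We turn to the spectrum. For $t>0$, put
\[
Q_H(t):=\sum_x(-1)^{r+\dim x}\sum_p(-1)^p\,p\left(\mathrm{Tr}(e^{-t\Delta_p}\mid\CE_x^+)-\mathrm{Tr}(e^{-t\Delta_p}\mid\CE_x^-)\right),
\]
and define by meromorphic continuation
\[
T_H:=\frac{d}{ds}\Big|_{s=0}\ \frac1{\Gamma(s)}\int_0^\infty\left(Q_H(t)-Q_H(\infty)\right)t^{s-1}\,dt .
\]
Lemma \ref{lem:CM} and \eqref{regx} give
\begin{equation}\label{RT}
\left(R_H^+/R_H^-\right)^{(-1)^{d_H}}\sim\exp T_H .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
The space of square integrable $\CE_x^\pm$-valued $p$-forms is the Hilbert sum, over the relevant $\sigma$ counted with multiplicity, of the spaces
\[
\left((\sigma_v\otimes\wedge^p\p^*\otimes E_v)^{K_v^0}\right)^\pm\otimes\Hom_{K_x}(o_x\otimes\tau,\sigma_f).
\]
By Kuga's lemma (\cite[II.2]{BW00}), $\Delta_p$ acts on this space by the Casimir eigenvalue of $E_v$ minus that of $\sigma_v$. This number depends only on the infinitesimal character of $\sigma_v$, hence only on the component $\Pi_v$ of the parameter. Call it $\beta(\Pi_v)$. It is the same for $G$ and $G'$, because both metrics come from the form $\half\tr(XY)$ on $\mathfrak{so}_{2n+1}(\BC)$.

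Each heat trace converges absolutely, so we may group the terms by parameter. By \eqref{EPu} and Proposition \ref{prop:spec},
\[
Q_H(t)=\sum_\Pi m(\Pi)\,e_H(\Pi_v)\,e^{-t\beta(\Pi_v)} .
\]
Here $\Pi$ runs over all symplectic cuspidal representations with $\Pi_u\cong\St$ and $\Pi_w\cong\pi_{\lambda_w}$ for real $w\neq v$, with no condition at $v$. The number $m(\Pi)$ of \eqref{mPi} is the same for the two groups, since they agree at the finite places other than $u$.

Theorem \ref{thm:arch} now gives $Q_G=(-1)^{n-1}Q_{G'}$, and so $T_G=(-1)^{n-1}T_{G'}$. Since $d_G=2n-1$ and $d_{G'}=n$, we deduce from \eqref{RT} that
\[
R_G^-/R_G^+\sim\left(R_{G'}^+/R_{G'}^-\right)^{(-1)^n(-1)^{n-1}}=R_{G'}^-/R_{G'}^+ .
\]
By Lemma \ref{lem:dual}, $R_H^+R_H^-\sim1$ for both groups. Hence $(R_G^\pm)^2\sim(R_{G'}^\pm)^2$, which proves the theorem.
\end{proof}

\section{Theta Lifts and Hyperbolic Regulators}\label{sec:theta}

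In this section we prove the following formula for an individual representation. No condition at $u$ is needed.

\begin{thm}[Hyperbolic Regulators]\label{thm:hyp}
Let $U$ have type $1$. Let $\sigma$ be an irreducible automorphic representation of $H(\BA)$ whose parameter $\Pi$ is cuspidal, with $\Pi_\infty\cong\pi_\lambda$. Let $\chi$ and $\chi'$ be quadratic Hecke characters such that $\chi_\infty\chi'_\infty=\sgn_v$ and
\[
\oL(\half,\Pi\otimes\chi)\cdot\oL(\half,\Pi\otimes\chi')\neq0 .
\]
Then, with $\delta:=(-1)^n\chi_v(-1)$,
\[
R^\delta(\sigma_f)\sim\frac{\oL(\half,\Pi\otimes\chi)}{\oL(\half,\Pi\otimes\chi')}.
\]
\end{thm}

Throughout this section, $U$ has type $q\in\{0,1\}$, and $\sigma$ is an irreducible automorphic representation of $H(\BA)$ whose parameter $\Pi$ is cuspidal, with $\Pi_\infty\cong\pi_\lambda$.

\subsection{Siegel modular forms of half-integral weight}
Fix the character $\psi$ of $\rk\backslash\BA$ whose real components are $x\mapsto e^{2\pi\mathrm ix}$. Let $\Mp_{2n}$ be the metaplectic double cover of $\mathrm{Sp}_{2n}$, and fix a Haar measure on $\Mp_{2n}(\BA)$. For a real place $w$, let $W_w$ be the irreducible representation of $\GL_n$ over $\Qb$ with highest weight $\lambda_w$. Let $D_w$ be the holomorphic discrete series representation of $\Mp_{2n}(\BR)$ with lowest $K$-type $W_w\otimes\det^{n+\frac12}$. Put $W:=\otimes_wW_w$.

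Let $\CS$ be the space of adelic holomorphic cusp forms on $\Mp_{2n}(\BA)$ of weight $W\otimes\det^{n+\frac12}$. A form $\phi\in\CS$ has classical Fourier coefficients $a_\phi(T,g)\in W\otimes\BC$. They are indexed by the totally positive symmetric matrices $T$ of size $n$ and by $g\in\Mp_{2n}(\BA_f)$. We call $\phi$ \emph{algebraic} if all of them lie in $W$.

\begin{lem}\label{lem:pet}
If two nonzero algebraic forms $\phi$ and $\phi'$ lie in the same irreducible $\Mp_{2n}(\BA_f)$-submodule of $\CS$, then their Petersson norms satisfy $\la\phi,\phi\ra\sim\la\phi',\phi'\ra$.
\end{lem}

\begin{proof}
Let $A$ be the $\Qb$-space of algebraic forms in the submodule. It is stable under $\Mp_{2n}(\BA_f)$. Forms are determined by their Fourier coefficients, so $A\otimes\BC\to\CS$ is injective. By irreducibility its image is the whole submodule. Apply Lemma \ref{lem:herm}.
\end{proof}

\subsection{The global theta correspondence}
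Let $\omega$ be the Weil representation of $\Mp_{2n}(\BA)\times\RO(U)(\BA)$ attached to $\psi$, realized on Schwartz functions on $U(\BA)^n$. Let $\Theta(\sigma)$ be the span of the functions
\[
g\mapsto\int_{H(\rk)\backslash H(\BA)}f(y)\sum_{x\in U^n}(\omega(g,y)\varphi)(x)\,dy,\qquad f\in\sigma,\ \varphi\in\omega .
\]
It is the sum of the theta lifts of the automorphic extensions of $\sigma$ to $\RO(U)=H\times\{\pm1\}$. Write $\chi_U$ for the discriminant character of $U$. The next proposition collects known results.

\begin{prp}\label{prop:theta}
\begin{enumerate}
\item The space $\Theta(\sigma)$ is nonzero if and only if $\oL(\half,\Pi)\neq0$. In that case it is irreducible and cuspidal, and its real components are the $D_w$.
\item Assume that $q=1$ and $\Theta(\sigma)\neq0$. Let $\chi$ be a quadratic Hecke character with $\chi_\infty=\sgn_v$ and $\oL(\half,\Pi\otimes\chi)\neq0$. Then there are a space $U^0$ of type $0$ and an irreducible automorphic representation $\sigma^0$ of $\SO(U^0)(\BA)$, with parameter $\Pi\otimes\chi$, such that $\Theta(\sigma^0)=\Theta(\sigma)$.
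\end{enumerate}
\end{prp}

\begin{proof}
We use the local dichotomy of \cite{AB98} and \cite{GS12}; see also \cite{GI18}. It makes two assertions. First, exactly one extension of $\sigma_w$ to $\RO(U_w)$ has a nonzero lift to $\Mp_{2n}(\rk_w)$. Second, an irreducible genuine representation of $\Mp_{2n}(\rk_w)$ has a nonzero lift to exactly one quadratic space of dimension $2n+1$ and given discriminant. In both cases the choice is governed by a local root number, and the local choices come from a global one exactly when the global root number is $1$.

For a first occurrence between these groups, the global lift is nonzero if and only if the local lifts and the central $L$-value are nonzero (\cite[\S\S9--10]{Ya14}; see also \cite{GQT14}). It is then irreducible and cuspidal, and lifting back returns the original space of automorphic forms (\cite{JS07}). In our situation all lifts to smaller groups vanish, since the unramified components of $\sigma$ are tempered.

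A nonzero central value forces the root number to be $1$. This gives (1), where the real components are identified in \cite{KV78} for definite $U_w$ and in \cite{Li90,AB98} for signature $(2n,1)$.

The standard $L$-function of $\Theta(\sigma)$ relative to $\psi$ is $\oL(s,\Pi\otimes\chi_U)$. So in (2) we obtain a space $U^0$ of dimension $2n+1$ with $\chi_{U^0}=\chi_U\chi$, and a representation $\sigma^0$ with parameter $\Pi\otimes\chi$ such that $\Theta(\sigma^0)=\Theta(\sigma)$. The determinant of $U$ is negative exactly at $v$, so that of $U^0$ is totally positive. Each $D_w$ is a lift from the positive definite space. By the dichotomy, $U^0$ is totally positive definite.
\end{proof}

\subsection{Lifting cohomology classes}
For a real place $w$, let
\[
P_w:U_w^n\to E_w\otimes W_w\otimes\BC
\]
be the equivariant polynomial map obtained by projecting $x^{\otimes|\lambda_w|}$ to the harmonic tensors of type $\lambda_w$. It is defined over $\Qb$. Let $\varphi_w^0$ be the standard Gaussian on $U_w^n$. If $U_w$ is definite, put $\varphi_w:=P_w\cdot\varphi_w^0$.

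Suppose that $q=1$. Write $U_v=U^+\oplus U^-$ for the decomposition fixed by $K_v\cong\RO(2n)$, so that $\p^*\cong U^+\otimes\sn$. Let $\varphi_v$ be the Schwartz form of Funke and Millson (\cite{FM06}), which takes values in $\wedge^n\p^*\otimes E_v\otimes W_v\otimes\BC$. In the Fock model it is a nonzero multiple of the polynomial
\begin{equation}\label{FM}
(z_1\wedge\dots\wedge z_n)\otimes P_v(z),\qquad z=(z_1,\dots,z_n)\in(U^+\otimes\BC)^n .
\end{equation}
Hence $\varphi_v$ is $K_v^0$-invariant, and $\iota$ acts on it by $(-1)^n$. Put $\nu:=(-1)^{n+1}$, and
\[
N(\sigma):=\begin{cases}\oH(\sigma_f)\otimes\sigma_f,&\textrm{if }q=0,\\ \oH(\sigma_f)^\nu\otimes\sigma_f,&\textrm{if }q=1.\end{cases}
\]
This is a $\Qb$-subspace of $\oH_H^{d_H}$, and we identify its elements with harmonic forms. For nonzero $\eta\in N(\sigma)$,
\begin{equation}\label{normeta}
\la\eta,\eta\ra\sim\begin{cases}1,&\textrm{if }q=0,\\ R^\nu(\sigma_f),&\textrm{if }q=1.\end{cases}
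\end{equation}
Indeed, in the first case the norm is a finite sum of algebraic numbers, and in the second $\oH(\sigma_f)^\nu$ is a line.

Let $\varphi_f$ be a $\Qb$-valued Schwartz function on $U(\BA_f)^n$. The theta series of $(\otimes_w\varphi_w)\otimes\varphi_f$ is a closed $E$-valued form of degree $d_H$ on $X_H(K)$, for small $K$. Let $\theta(\eta,\varphi_f)$ be the integral of its wedge product with $\eta\in N(\sigma)$. Here the coefficients are paired by an invariant bilinear form on $E$.

\begin{lem}\label{lem:alg}
With a suitable normalization of the $\varphi_w$, independent of $U$ and $\sigma$ for each type, every $\theta(\eta,\varphi_f)$ is an algebraic form in $\CS$. If $\Theta(\sigma)\neq0$, then $\theta(\eta,\varphi_f)\neq0$ for some $\eta$ and $\varphi_f$ as above.
\end{lem}

\begin{proof}
The coordinates of $\theta(\eta,\varphi_f)$ lie in $\Theta(\sigma)$, so they are cuspidal. The group $\Mp_{2n}(\BA_f)$ preserves the $\Qb$-valued Schwartz functions. So it suffices to consider the coefficients $a(T,1)$.

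If $q=0$, then $\theta(\eta,\varphi_f)$ is a finite sum of classical theta series with algebraic pluriharmonic coefficients, and the first assertion is clear. If $q=1$, we use the theorem of Funke and Millson (\cite{FM06}, extending \cite{KM90}). It says that the lift of a closed form is holomorphic. It also evaluates the contribution to $a(T,1)$ of each of the finitely many orbits of $x\in U^n$ with Gram matrix $2T$. This contribution is a value of $\varphi_f$ times
\[
\int_{C_x}\big(\eta,\ \otimes_wP_w(x)\big),
\]
where $C_x$ is the compact, oriented, totally geodesic $n$-cycle attached to $x^\perp$. In \cite{FM06} the coefficients are trivial at the places $w\neq v$. The evaluation there is made for one $x$ at a time, and we apply it to the closed $E_v$-valued form obtained by contracting $\eta$ with $\otimes_{w\neq v}P_w(x)$. Now $\otimes_wP_w(x)$ is a flat section of $E\otimes W$ along $C_x$, and the class of $\eta$ is defined over $\Qb$. So the integral lies in $W$.

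Assume that $\Theta(\sigma)\neq0$. By Howe duality, the global lift is the tensor product of the local maps $\omega_w\to\sigma_w^\vee\otimes\Theta(\sigma)_w$. Algebraic vectors span the finite components. So it suffices to show, for each real $w$, that the image of $\varphi_w$ pairs nontrivially with the component of $\eta$ at $w$. For definite $U_w$ this is \cite{KV78}.

Let $w=v$ and $q=1$. We argue as in \cite{BMM17}. The lowest $K_v$-type $\kappa$ of $\sigma_v$ has highest weight $\lambda_v+(1,\dots,1)$. It is of minimal degree $|\lambda_v|+n$, and it corresponds to the lowest $K$-type of $D_v$ in the joint harmonics (\cite{Li90,AB98}). By \cite{Ho89}, the local map is injective on the joint harmonics of type $\kappa$ in the variables $z\in(U^+\otimes\BC)^n$. Evaluate \eqref{FM} at a basis of a maximal isotropic subspace of $U^+\otimes\BC$. The result has a nonzero component of weight $\lambda_v+(1,\dots,1)$, which is the highest weight of $\wedge^n\p^*\otimes E_v$. So the $\kappa$-component of \eqref{FM} is nonzero. It has degree $|\lambda_v|+n$ and involves only the variables $z$, so it is jointly harmonic.

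Thus the image of $\varphi_v$ in $(\sigma_v^\vee\otimes\wedge^n\p^*\otimes E_v)^{K_v^0}\otimes D_v\otimes W_v$ is nonzero. In the first factor it lies in the eigenline of $\iota$ with eigenvalue $(-1)^n$. The wedge product is a perfect pairing, and $\iota$ changes its sign. So this line pairs nontrivially with the line of eigenvalue $\nu$ for $\sigma_v$, which is the one that occurs in $\eta$.
\end{proof}

\begin{lem}\label{lem:rallis}
There are constants $A_0,A_1\in\BC$, depending only on $\rk$, $v$, $n$ and $\lambda$, with the following property. For $U$ of type $q$, and all $\sigma$, $\eta$ and $\varphi_f$ as above, the form $\phi=\theta(\eta,\varphi_f)$ satisfies
\[
\la\phi,\phi\ra\in\Qb\cdot A_q\cdot\oL(\half,\Pi)\cdot\la\eta,\eta\ra .
\]
\end{lem}

\begin{proof}
We use the Haar measure on $H(\BA)$ that underlies the integrals of Section \ref{sec:reg}. Its infinite part depends only on $q$, and its finite part has rational volumes. Let $S$ be a large finite set of places containing the real ones. By the Rallis inner product formula (\cite[\S10]{Ya14}, \cite[\S11]{GQT14}), the inner product of the lifts of $(f_1,\varphi_1)$ and $(f_2,\varphi_2)$ is
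\begin{equation}\label{rallis}
c\cdot\frac{\oL^S(\half,\Pi)}{\prod_{i=1}^n\zeta_\rk^S(2i)}\int_{\prod_{w\in S}H_w}\la\omega(y)\varphi_1,\varphi_2\ra\,\la\sigma(y)f_1,f_2\ra\,dy .
\end{equation}
Up to an algebraic factor, $c$ depends only on the measure on $\Mp_{2n}(\BA)$. The integral converges absolutely because $\sigma$ is tempered. The Euler factors at the finite places of $S$ are nonzero algebraic numbers, and the archimedean $L$-factors depend only on $\lambda$.

Let $w\in S$ be finite, with residue field of order $q_w$. Normalize the inner product of $\sigma_w$ by Lemma \ref{lem:herm}, and take algebraic vectors. The local integral at $w$ is the value at $s=0$ of a doubling zeta integral. The latter is obtained by inserting a factor $\|y\|^{-s}$, where $\|\cdot\|$ is a proper height function on $H_w$ whose values are powers of $q_w$. Each coefficient of this series in $q_w^{-s}$ is the integral of a locally constant $\Qb$-valued function over an open compact set, so it is algebraic. The series is a rational function of $q_w^{-s}$ (\cite{PSR87,Ya14}). So this rational function is defined over $\Qb$, and its value at $s=0$ is algebraic.

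At the real places, the data $\sigma_w$ and $\varphi_w$, and the line that contains the component of $\eta$, depend only on $\lambda$ and $q$. So the real places contribute a fixed constant times $\la\eta,\eta\ra$ to \eqref{rallis}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}
Let $\sigma_\chi$ be the twist of $\sigma$ by the composite of $\chi$ and the spinor norm. Its parameter is $\Pi\otimes\chi$. This composite is a locally constant function on $X_H(K)$ with values $\pm1$, for small $K$, and $\iota$ multiplies it by $\chi_v(-1)$. Multiplication by it preserves both the algebraic classes and the $L^2$-product. Since $\nu\chi_v(-1)=-\delta$, we obtain
\[
R^\nu((\sigma_\chi)_f)\sim R^{-\delta}(\sigma_f).
\]

By Proposition \ref{prop:theta}, applied to $\sigma_\chi$ and the character $\chi\chi'$, we have
\[
0\neq\Theta(\sigma_\chi)=\Theta(\sigma^0),
\]
where $\sigma^0$ lives on a space of type $0$ and has parameter $\Pi\otimes\chi'$. Lemma \ref{lem:alg} provides nonzero algebraic forms $\phi$ and $\phi^0$, lifted from $N(\sigma_\chi)$ and $N(\sigma^0)$ respectively. The lowest $K$-type of each $D_w$ has multiplicity one. So the forms in $\CS$ with coordinates in $\Theta(\sigma_\chi)$ make up an irreducible $\Mp_{2n}(\BA_f)$-module. By Lemmas \ref{lem:pet} and \ref{lem:rallis} and by \eqref{normeta}, the constants $A_0$ and $A_1$ are nonzero and
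\[
A_1\cdot\oL(\half,\Pi\otimes\chi)\cdot R^{-\delta}(\sigma_f)\sim\la\phi,\phi\ra\sim\la\phi^0,\phi^0\ra\sim A_0\cdot\oL(\half,\Pi\otimes\chi').
\]
The hypotheses are symmetric in $\chi$ and $\chi'$, and exchanging them changes the sign of $\delta$. Therefore
\[
R^{-\delta}(\sigma_f)\sim\frac{A_0}{A_1}\cdot\frac{\oL(\half,\Pi\otimes\chi')}{\oL(\half,\Pi\otimes\chi)}\qquad\textrm{and}\qquad R^{\delta}(\sigma_f)\sim\frac{A_0}{A_1}\cdot\frac{\oL(\half,\Pi\otimes\chi)}{\oL(\half,\Pi\otimes\chi')}.
\]
Multiply these two relations. By Lemma \ref{lem:dual} we find that $(A_0/A_1)^2\sim1$. So $A_0/A_1$ is algebraic, and the second relation is the theorem. \qed

\section{Shalika Periods and the End of the Proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that for each $\Pi\in\CF$ we are given quadratic Hecke characters $\chi_\Pi$ and $\chi'_\Pi$, with infinite parts $\varepsilon$ and $\varepsilon'$, for which the two twisted central values are nonzero. Apply in turn Proposition \ref{prop:period}, Theorem \ref{thm:comp}, and Theorem \ref{thm:hyp} for each factor of $R^\delta_{G'}$. This gives
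\begin{equation}\label{final}
\frac{c^\delta(M_v)}{c^{-\delta}(M_v)}\sim R_G^\delta\sim R_{G'}^\delta\sim\prod_{\Pi\in\CF}\left(\frac{\oL(\half,\Pi\otimes\chi_\Pi)}{\oL(\half,\Pi\otimes\chi'_\Pi)}\right)^{m(\Pi)}.
\end{equation}
Part (2) follows from \eqref{final} and \eqref{JLST}. In Part (1) there is nothing to prove if one of the two numbers is zero. Otherwise every factor of both products is nonzero, and we apply \eqref{final} with $\chi_\Pi=\chi$ and $\chi'_\Pi=\chi'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main} (2), the class of
\[
\prod_{\Pi\in\CF}\Omega_\varepsilon(\Pi)^{m(\Pi)}\Big/\prod_{v\mid\infty}c^{(-1)^n\varepsilon_v(-1)}(M_v)
\]
in $\BC^\times/\Qb^\times$ does not change when $\varepsilon$ is changed at one place. So it is independent of $\varepsilon$. Let $\Gamma_\BC(s):=2(2\pi)^{-s}\Gamma(s)$. At a critical point,
\[
\oL(\half+j,\pi_\lambda\otimes\chi_\infty)=\prod_{w\mid\infty}\prod_{i=1}^n\Gamma_\BC(j+\lambda_{w,i}+n-i+1)\sim\pi^{-jn[\rk:\BQ]}\cdot\oL(\half,\pi_\lambda).
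\]
Take the product of \eqref{JLST} over $\CF$ with the exponents $m(\Pi)$, and divide by the archimedean factors. Since $d=n\sum_\Pi m(\Pi)$, the corollary follows with $\varepsilon=\chi_\infty\sgn^j$.
\end{proof}

We close with a remark on individual representations.

\begin{rmk}
Proposition \ref{prop:period} and Theorem \ref{thm:hyp} are proved for one representation at a time. The product over $\CF$ enters only through Lemma \ref{lem:CM}, because the Hecke correspondences act on the de Rham complex but not on a Morse--Smale complex. Let $\sigma_f$ and $\sigma'_f$ be representations of $G(\BA_f)$ and $G'(\BA_f)$ with the same parameter $\Pi\in\CF$. We expect that
\[
R^\pm(\sigma_f)\sim R^\pm(\sigma'_f).
\]
If $\varepsilon$ and $\varepsilon'$ are visible for $\Pi$, the two results just quoted show that this is equivalent to the relation $c^\delta/c^{-\delta}\sim\Omega_\varepsilon(\Pi)/\Omega_{\varepsilon'}(\Pi)$ for the motive $\oH(\sigma_f)$ of rank $2n$.
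\end{rmk}

\end{document}
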